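\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{constr}[thm]{Construction}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\IA}{\mathbb{A}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Alternating groups near the Ramanujan bound]{Cayley graphs of alternating groups\\ near the Ramanujan bound}
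\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct explicit \(d\)-regular Cayley graphs of infinitely many alternating groups, with \(d\) fixed and arbitrarily large, whose nontrivial eigenvalues have absolute value at most \(6\sqrt{d-1}\).
This answers, up to a factor three, the question of Breuillard--Lubotzky whether alternating groups can be made into Ramanujan graphs.
It improves on the bound \(d^{1/2+o(1)}\) of Jeronimo--Mittal--Roy--Wigderson.
We also show that three fixed polynomial automorphisms of the plane make the groups \(\Alt(p^2)\) into expanders.
The proof realizes the adjacency operator as part of the intersection matrix of rational curves on a surface in positive characteristic, and applies the Hodge index theorem.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Cayley graphs of finite simple groups are among the main sources of expanders.
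For a finite group \(G\) and a symmetric subset \(\Sigma\subseteq G\) of size \(d\), let \(\lambda(G,\Sigma)\) be the norm of the adjacency operator of the Cayley graph on the functions with sum zero.
By the Alon--Boppana theorem \cite{Nilli}, we have \(\lambda(G,\Sigma)\geq 2\sqrt{d-1}-o(1)\) when \(d\) is fixed and \(|G|\) grows.
Graphs for which \(2\sqrt{d-1}\) is an upper bound are called Ramanujan.
Such Cayley graphs were constructed for groups of type \(\PSL_2\) by Lubotzky--Phillips--Sarnak, Margulis and Morgenstern \cite{LPS,Margulis,Morgenstern}, using the Ramanujan conjecture for \(\mathrm{GL}_2\).

For alternating groups there is no such link with automorphic forms, and much less is known.
Kassabov \cite{Kassabov} proved that they have expanding generating sets of bounded size.
Caprace--Kassabov \cite{CapraceKassabov} gave simple examples for certain degrees, consisting of polynomial automorphisms in at least three variables.
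Breuillard--Lubotzky \cite[Problem 3.1(c)]{BreuillardLubotzky} ask for more: is there a fixed \(d\) for which infinitely many alternating groups have a \(d\)-regular Ramanujan Cayley graph?
This question, and the problem of how good the spectral gap can be, are listed as open in the recent paper \cite{Cubic}.

The best bound in the literature that we are aware of is due to Jeronimo--Mittal--Roy--Wigderson \cite{JMRW}, who amplify Kassabov's generating sets to obtain \(\lambda\leq d^{1/2+o(1)}\).
For random permutations of \(n\) letters, Cassidy \cite{Cassidy} proved an asymptotically optimal bound for the action on tuples whose length is a small power of \(n\).
The Cayley graph, however, corresponds to tuples of length \(n\).
The goal of this paper is to reach the optimal order of magnitude \(\sqrt{d}\), with explicit generators and a small constant.

\subsection{The main theorems}

Let \(q\) be a power of a prime \(p\geq 5\), and let \(K\) be any finite extension of \(\IF_q\).
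Choose \(\theta\in K^\times\) such that \(K=\IF_p(\theta)\).
For \(t\in \IF_q\), consider the permutation of \(K^2\) given by
\begin{equation}\label{eq:generators}
	g_t(x,y)=\left(x',\ y+\theta t x'+t^2(x'^2+1)\right), \qquad \text{where } x'=x+ty.
\end{equation}

\begin{thm}\label{intro-main}
	Assume \(q\geq 41\).
	Then \(\Sigma=\{g_t,g_t^{-1}\mid t\in \IF_q^\times\}\) has \(d=2q-2\) elements, generates \(\Alt(K^2)\), and satisfies
	\[\lambda(\Alt(K^2),\Sigma)\leq 8\sqrt{q}+2\leq 6\sqrt{d-1}.\]
\end{thm}

The degree does not depend on \(K\).
Thus, for fixed \(q\), each of the groups \(\Alt(q^{2m})\) with \(m\geq 1\) has a \(d\)-regular Cayley graph within a factor three of the Ramanujan bound.
At the cost of a larger constant, all large degrees occur.

\begin{cor}\label{intro-all degrees}
	For every \(d\geq 248\), there are infinitely many \(n\) such that \(\Alt(n)\) has a symmetric generating set \(\Sigma\) of size \(d\) with \(\lambda(\Alt(n),\Sigma)\leq 71\sqrt{d}\).
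\end{cor}

Theorem \ref{intro-main} also shows that the associated random walks mix in nearly the least possible time, cf.~Corollary \ref{mixing}.
Letting the characteristic vary instead of \(K\), we obtain a nonlinear analogue of Selberg's theorem on the groups \(\SL_2(\IF_p)\).

\begin{thm}\label{intro-plane}
	For every prime \(p\geq 5\), the permutations
	\[\alpha(x,y)=(x+y,y),\qquad \beta(x,y)=(x,y+x),\qquad \gamma(x,y)=(x,y+x^2+1)\]
	generate \(\Alt(\IF_p^2)\).
	The resulting Cayley graphs form a family of expanders.
\end{thm}

This is the two-dimensional counterpart of the expanders on \(\Alt(p^3-1)\) from \cite{CapraceKassabov}.
The argument of loc.~cit.~rests on criteria for property (T), and needs at least three variables.

\begin{rmk}
	Let us say what is and is not proved here.
	\begin{enumerate}
		\item We do not obtain the constant \(2\), so the question of Breuillard--Lubotzky in its exact form remains open.
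		Remark \ref{limit of method} explains why our estimate cannot reach it.
		\item As in that question, our results concern infinitely many alternating groups.
		The weaker bound of \cite{JMRW} holds for all of them.
		\item The classification of finite simple groups enters only through \cite{Guralnick}, to identify the group generated by \(\Sigma\).
		The spectral estimate does not depend on it.
	\end{enumerate}
\end{rmk}

\subsection{Curves on Lang surfaces}

Write \(K^2=\IA^N(\IF_q)\), so that \(t\mapsto g_t\) becomes a polynomial family of automorphisms of \(\IA^N\).
If \(F\) denotes the Frobenius of \(\IA^N\), the equation \(g_s(x)=g_t(Fx)\) defines a smooth surface, \'etale over the \((s,t)\)-plane.
Over the lines \(t=s\) and \(t=s^q\), it splits into rational curves \(E_x\) and \(Z_y\), indexed by \(x,y\in \IF_q^N\).
After adding points at infinity, we will find
\[E_x\cdot Z_y=\#\{t\in \IF_q\mid g_t(x)=y\},\qquad E_x^2=-4,\qquad Z_y^2=-4q.\]
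The Hodge index theorem then bounds the second singular value of \(\sum_t g_t\) by \(4\sqrt{q}\).

These self-intersection numbers depend only on degrees in the parameter \(t\), and not on \(N\).
We may therefore replace \(\IA^N\) by a power so large that the group has a free orbit on its rational points.
This treats all irreducible representations at once.

\begin{rmk}
	Let us indicate where the ingredients come from.
	\begin{enumerate}
		\item Applying the Hodge index theorem to the diagonal and the graph of Frobenius is the mechanism behind Weil's proof of the Riemann hypothesis for curves, in the form given by Mattuck--Tate and Grothendieck \cite{MattuckTate,Grothendieck}.
		\item Our surface is a nonlinear version of the Lang torsor, and resembles the compactified Deligne--Lusztig surfaces of \cite[\S 9]{DeligneLusztig}.
		For Shimura varieties, intersection matrices of supersingular cycles were identified with matrices of Hecke operators in \cite{TianXiao,XiaoZhu}.
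		There, knowledge of the spectrum gives information about cycles, whereas we argue in the opposite direction.
		\item The idea of producing alternating groups by letting polynomial automorphisms act on points over field extensions is taken from \cite{CapraceKassabov}.
	\end{enumerate}
\end{rmk}

\subsection{Outline}

In \S\ref{Sec:Families}, we introduce the width of a family of automorphisms, and bound it for the family \eqref{eq:generators}.
In \S\ref{Sec:Surfaces}, we construct the surface and deduce the spectral estimate.
Next, in \S\ref{Sec:Generation} we show that our permutations generate the alternating group.
The results stated above are then proved in \S\ref{Sec:Gaps}.

\subsection{Notation}

We write \(k=\IF_q\), and fix an algebraic closure \(\overline{k}\).
The map \(F\colon \IA^N\to \IA^N\) raises each coordinate to the \(q\)-th power.
Products of maps are compositions, so that \(gh\) means first \(h\), then \(g\).
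Matrices act on column vectors.
Representations of finite groups are unitary and finite dimensional, and \(\|-\|\) denotes the norm of a vector or the operator norm.

\section{Families of polynomial automorphisms}\label{Sec:Families}

\subsection{The width of a family}

By a \emph{family of automorphisms} of \(\IA^N\), we mean an automorphism \(g\) of \(\IA^N_{k[t]}\) over \(k[t]\).
In other words, both \(g_t(x)\) and \(g_t^{-1}(x)\) are given by polynomials in \(t\) and \(x\) with coefficients in \(k\).

\begin{dfn}\label{def width}
	Let \(a,b\geq 1\) be integers, and let \(s,\delta\) be variables.
	A polynomial in \(s,\delta,x\) is \emph{\(a\)-bounded} if every monomial \(s^i\delta^jx^\nu\) appearing in it satisfies \(i\leq aj\).
	A family \(g\) has \emph{width at most \((a,b)\)} if the coordinates of \(g_s^{-1}g_{s+\delta}(x)\) are \(a\)-bounded, and those of \(g_{s+\delta}g_s^{-1}(x)\) are \(b\)-bounded.
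\end{dfn}

In that case, substituting \(s=\sigma^{-1}\) shows that
\begin{equation}\label{eq:h}
	h_1(\sigma,v,x):=g_{s}^{-1}g_{s+\sigma^av}(x)\qquad \text{and}\qquad h_2(\sigma,w,x):=g_{s+\sigma^bw}\,g_{s}^{-1}(x)
\end{equation}
are polynomial in all their arguments.
Moreover, we have \(h_1(\sigma,0,x)=h_2(\sigma,0,x)=x\).

\begin{rmk}\label{permanence}
	The width behaves well under the following two operations.
	\begin{enumerate}
		\item If \(g\) has width at most \((a,b)\), then so does the family acting diagonally on \((\IA^N)^n\), for any \(n\geq 1\).
		\item Let \(K/k\) have degree \(m\), and let \(g\) be a family of automorphisms of \(\IA^N\) with coefficients in \(K\), of width at most \((a,b)\).
		Expand the coordinates of \(x\), but not the parameter, in a \(k\)-basis of \(K\).
		This gives a family of automorphisms of \(\IA^{mN}\) over \(k\), which induces the permutations \(g_t\) of \(k^{mN}=K^N\) for \(t\in k\).
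		No new powers of \(s\) and \(\delta\) appear, so it still has width at most \((a,b)\).
	\end{enumerate}
\end{rmk}

\subsection{A family of automorphisms of the plane}

\begin{nota}\label{notation uv}
	Let \(K\) and \(\theta\) be as in the introduction.
	We set
	\[P_t(x)=\theta tx+t^2(x^2+1),\qquad U_t(x,y)=(x+ty,y),\qquad V_t(x,y)=(x,y+P_t(x)).\]
	Then the family \eqref{eq:generators} is \(g_t=V_tU_t\), and \(g_0\) is the identity.
\end{nota}

\begin{lem}\label{width computation}
	The family \(g_t=V_tU_t\) has width at most \((4,4)\).
\end{lem}
\begin{proof}
	Give \(s\) weight \(1\), give \(\delta\) weight \(-4\), and give \(x,y\) weight \(0\).
	Define the weight of a polynomial as the largest weight of its monomials, so that being \(4\)-bounded means having weight at most \(0\).
	Put \(t=s+\delta\).
	Then \(t\) has weight \(1\), and \(t^2-s^2=\delta(2s+\delta)\) has weight at most \(-3\).

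	The automorphism \(g_s^{-1}g_t=U_{-s}V_s^{-1}V_tU_t\) sends \((x,y)\) to \((x+\delta y-s\eta,\ y+\eta)\), where
	\[\eta=\theta\delta(x+ty)+(t^2-s^2)\left((x+ty)^2+1\right).\]
	Since \(\eta\) has weight at most \(-1\), both coordinates have weight at most \(0\).

	Next, put \(\xi=\delta(y-P_s(x))\), which has weight at most \(-2\).
	The automorphism \(g_tg_s^{-1}=V_tU_\delta V_s^{-1}\) sends \((x,y)\) to
	\[\left(x+\xi,\ y+\left(P_t(x)-P_s(x)\right)+\theta t\xi+t^2(2x\xi+\xi^2)\right).\]
	Here \(P_t(x)-P_s(x)\) has weight at most \(-3\), and the last two terms have weight at most \(-1\) and \(0\).
\end{proof}

\section{Curves on Lang surfaces}\label{Sec:Surfaces}

In this section, \(q\) is an arbitrary prime power, and \(g\) is a family of automorphisms of \(\IA^N\) over \(k\), of width at most \((a,b)\).
All schemes are taken over \(\overline{k}\).
Since \(g\) has coefficients in \(k\), we have
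\begin{equation}\label{eq:Frobenius}
	F(g_s(x))=g_{s^q}(Fx).
\end{equation}

\subsection{The surface and its partial compactification}

\begin{constr}\label{construction surface}
	Using the polynomial maps \eqref{eq:h}, we define three closed subschemes of \(\IA^2\times \IA^N\):
	\begin{align*}
		S_0&=\{(s,t,x)\mid x=g_s^{-1}g_t(Fx)\},\\
		S_1&=\{(\sigma,v,x)\mid x=h_1(\sigma,v,Fx)\},\\
		S_2&=\{(\sigma,w,y)\mid y=h_2(\sigma^q,w,Fy)\}.
	\end{align*}
	The differential of \(F\) vanishes.
	Hence, in each case the Jacobian matrix of the \(N\) equations with respect to the last \(N\) variables is the identity.
	So each \(S_i\) is \'etale over \(\IA^2\), and in particular a smooth affine surface.

	Let \(S'\subseteq S_0\) be the open subset where \(s\neq 0\).
	By the definition of \(h_1\), the substitution
	\begin{equation}\label{eq:chart1}
		\sigma=s^{-1},\qquad t-s=\sigma^av
	\end{equation}
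	identifies \(S'\) with the open subset \(\{\sigma\neq 0\}\) of \(S_1\).
	On the other hand, in the coordinate \(y=g_s(x)\), the equation of \(S_0\) reads \(y=g_tg_{s^q}^{-1}(Fy)\) by \eqref{eq:Frobenius}.
	Thus the substitution
	\begin{equation}\label{eq:chart2}
		\sigma=s^{-1},\qquad t-s^q=\sigma^{qb}w,\qquad y=g_s(x)
	\end{equation}
	identifies \(S'\) with the open subset \(\{\sigma\neq 0\}\) of \(S_2\).
	The \emph{Lang surface} \(S\) of \(g\) is obtained by gluing \(S_0\), \(S_1\) and \(S_2\) along their common open subset \(S'\).
\end{constr}

The surface \(S\) is smooth and of finite type.
It is not proper, and need not be connected.

\begin{lem}\label{separated}
	The Lang surface is separated.
\end{lem}
\begin{proof}
	Let \(R\) be the coordinate ring of \(S'\), and \(R_i\subseteq R\) the image of the coordinate ring of \(S_i\).
	We have to show that any two of the \(R_i\) generate \(R\).
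	Note that \(R=R_0[\sigma]=R_1[s]\).
	As \(\sigma\) lies in both \(R_1\) and \(R_2\), this settles the two pairs involving \(R_0\).
	Finally, the ring generated by \(R_1\) and \(R_2\) contains
	\[\sigma^{q-2}+\sigma^{q-1}(\sigma^av-\sigma^{qb}w)=\sigma^{q-2}+\sigma^{q-1}(s^q-s)=s,\]
	and hence equals \(R\).
\end{proof}

\subsection{The intersection matrix}

For \(x\in k^N\), let \(E_x\subseteq S\) be the union of the curves
\[\{(s,s,x)\}\subseteq S_0\qquad \text{and}\qquad \{(\sigma,0,x)\}\subseteq S_1.\]
Similarly, for \(y\in k^N\), let \(Z_y\subseteq S\) be the union of the curves
\[\{(s,s^q,g_s^{-1}(y))\}\subseteq S_0\qquad \text{and}\qquad \{(\sigma,0,y)\}\subseteq S_2.\]
In both cases two affine lines are glued along \(\sigma=s^{-1}\).
So \(E_x\) and \(Z_y\) are isomorphic to \(\IP^1\), and they are closed in \(S\) by Lemma \ref{separated}.

\begin{prop}\label{intersection numbers}
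	The curves \(E_x\) are pairwise disjoint, and so are the curves \(Z_y\).
	Moreover, we have
	\[E_x\cdot Z_y=\#\{t\in k\mid g_t(x)=y\},\qquad E_x^2=-a,\qquad Z_y^2=-qb.\]
\end{prop}
\begin{proof}
	On the subscheme \(\{t=s\}\) of \(S_0\), and on the subscheme \(\{v=0\}\) of \(S_1\), the defining equation becomes \(x=Fx\).
	These subschemes are therefore reduced, and are the disjoint unions of the parts of the \(E_x\) lying in the respective charts.
	In the same way, \(\{t=s^q\}\subseteq S_0\) and \(\{w=0\}\subseteq S_2\) are given by \(y=Fy\), and are the disjoint unions of the parts of the \(Z_y\).

	It follows that the conormal bundle of \(E_x\) is generated by \(t-s\) on \(E_x\cap S_0\), and by \(v\) on \(E_x\cap S_1\).
	By \eqref{eq:chart1}, the section \(t-s\) vanishes to order exactly \(a\) at the point \(\sigma=0\).
	So the conormal bundle has degree \(a\), i.e., \(E_x^2=-a\).
	The same argument using \eqref{eq:chart2} gives \(Z_y^2=-qb\).

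	The point at infinity of \(E_x\) lies in \(S_1\setminus S'\), which is disjoint from \(S_0\cup S_2\supseteq Z_y\).
	Hence \(E_x\) and \(Z_y\) can only meet in \(S_0\).
	There, they meet at the points \((t,t,x)\) with \(t^q=t\) and \(g_t(x)=y\).
	These intersections are transverse, since the curves \(t=s\) and \(t=s^q\) meet transversally in \(\IA^2\) and \(S_0\to \IA^2\) is \'etale.
\end{proof}

\subsection{The spectral estimate}

We will use the Hodge index theorem in the following form.

\begin{lem}\label{Hodge index}
	Let \(C_1,\ldots,C_r\) be proper curves on a smooth separated surface of finite type over \(\overline{k}\), and assume their union is connected.
	Then the quadratic form \(c\mapsto \sum_{i,j}c_ic_j\,C_i\cdot C_j\) on \(\IR^r\) is not positive definite on any plane.
\end{lem}
\begin{proof}
	We may replace the surface by the connected component containing the curves.
	By Nagata's compactification theorem and resolution of singularities for surfaces \cite{Nagata,Lipman}, it is then open in a smooth proper surface.
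	The latter is projective \cite[Remark II.4.10.2]{Hartshorne}, and passing to it does not change the intersection numbers of the \(C_i\).
	By \cite[Theorem V.1.9]{Hartshorne}, the intersection form on its real divisors modulo numerical equivalence has exactly one positive eigenvalue.
\end{proof}

\begin{prop}\label{spectral estimate}
	Assume that \(g_0\) is the identity, and let \(G\subseteq \Sym(k^N)\) be the group generated by the permutations \(g_t\) with \(t\in k\).
	Then every representation \(\rho\) of \(G\) without nonzero invariant vectors satisfies
	\[\Big\|\sum_{t\in k}\rho(g_t)\Big\|\leq \sqrt{abq}.\]
\end{prop}
\begin{proof}
	Let \(n=q^N\), and let \(\omega\in (k^N)^n\) be a tuple listing all points of \(k^N\).
	Its stabilizer in \(G\) is trivial, so we may identify its orbit with \(G\).
	By Remark \ref{permanence} (1), the diagonal family on \((\IA^N)^n\) has width at most \((a,b)\).
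	On its Lang surface, consider the curves \(E_x\) and \(Z_y\) with \(x,y\in G\).
	The curve \(E_x\) meets \(Z_{g_tx}\) for each \(t\in k\), and in particular it meets \(Z_x\).
	As the \(g_t\) generate \(G\), the union of these curves is connected.

	Let \(A\) be the operator of left multiplication by \(\sum_{t\in k}g_t\) on \(\IR[G]\), with its standard inner product.
	By Proposition \ref{intersection numbers}, the self-intersection of \(\sum_x e(x)E_x+\sum_y f(y)Z_y\) equals
	\[Q(e,f)=-a\|e\|^2-qb\|f\|^2+2\langle Ae,f\rangle.\]
	The operator \(A\) and its transpose act by \(q\) on the constant functions, and preserve their orthogonal complement.
	Let \(\mu\leq q\) be the norm of \(A\) on this complement.
	Every nontrivial irreducible representation occurs in its complexification, so it suffices to show \(\mu\leq \sqrt{abq}\).

	Suppose not, and put \(\mu_1=q\) and \(\mu_2=\mu\).
	The singular value decomposition gives orthonormal pairs \(e_1,e_2\) and \(f_1,f_2\) such that \(Ae_i=\mu_if_i\).
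	The two vectors \(D_i=(\sqrt{qb}\,e_i,\sqrt{a}\,f_i)\) are orthogonal for \(Q\), and
	\[Q(D_i)=2\sqrt{abq}\left(\mu_i-\sqrt{abq}\right)>0.\]
	So \(Q\) is positive definite on their span, contradicting Lemma \ref{Hodge index}.
\end{proof}

\begin{rmk}\label{limit of method}
	\begin{enumerate}
		\item Let \(f\in k[t]\) have degree \(e\geq 2\) and no constant term.
		The family \(g_t(x)=x+f(t)\) has width at most \((e-1,e-1)\), and the proposition recovers Weil's bound \((e-1)\sqrt{q}\) for additive character sums.
		\item The proposition bounds the second eigenvalue of a connected \(q\)-regular bipartite graph on \(G\sqcup G\).
		If \(ab\leq 3\) and \(q\geq 5\), the bound is smaller than \(2\sqrt{q-1}\), so that \(|G|\) is bounded in terms of \(q\) by the Alon--Boppana theorem.
		If \(ab\geq 4\), the bound is larger than \(2\sqrt{q-1}\).
		Thus, for \(q\geq 5\), no choice of families makes the proposition certify infinitely many of these graphs as Ramanujan.
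	\end{enumerate}
\end{rmk}

\section{Generation of alternating groups}\label{Sec:Generation}

Throughout this section, \(K\) is a finite field of characteristic \(p\geq 5\).
We denote by \(T\subseteq \Sym(K^2)\) the group of translations.

\subsection{Recollections on finite groups}

We will need the following classical results.

\begin{enumerate}
	\item[(a)] (Dickson, cf.~\cite[Chapter 3, \S 6]{Suzuki}.)
	Let \(L\subseteq \SL_2(\overline{\IF}_p)\) be a finite subgroup which preserves no line and no unordered pair of lines.
	Then its image in \(\PGL_2(\overline{\IF}_p)\) is either isomorphic to \(\Alt(4)\), \(\Sym(4)\) or \(\Alt(5)\), or conjugate to \(\PSL_2(K_0)\) or \(\PGL_2(K_0)\) for a finite field \(K_0\).
	\item[(b)] (Burnside, cf.~\cite[Theorem 4.1B]{DixonMortimer}.)
	A finite \(2\)-transitive group \(G\) has a transitive normal subgroup \(M\) which is either regular and elementary abelian, or nonabelian simple with \(G\subseteq \Aut(M)\).
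	\item[(c)] (Guralnick \cite[Theorem 1]{Guralnick}.)
	Suppose a nonabelian finite simple group \(M\) has a subgroup of prime power index \(n>1\), with \(n\notin\{11,23,27\}\).
	Then either \(M\cong \Alt(n)\), or \(M\cong \PSL_e(r)\) and \(n=(r^e-1)/(r-1)\).
	\item[(d)] (Zsigmondy \cite{Zsigmondy}.)
	If \(\ell\) is prime, \(j\geq 3\) and \((\ell,j)\neq (2,6)\), then there is a prime modulo which \(\ell\) has multiplicative order \(j\).
\end{enumerate}

The next lemma is well known, cf.~\cite{Mortimer}.
We include a proof for the convenience of the reader.

\begin{lem}\label{overgroups}
	Let \(G\subseteq \Sym(K^2)\) be a subgroup containing \(T\rtimes \SL_2(K)\).
	Then either \(G\) normalizes \(T\), or \(G\) contains \(\Alt(K^2)\).
\end{lem}
\begin{proof}
	The group \(G\) is \(2\)-transitive of degree \(n=|K|^2\), an odd square with \(n\geq 25\).
	Let \(M\) be as in (b).

	First suppose that \(M\) is regular.
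	Then it is a \(p\)-group normalized by the \(p\)-group \(T\), so some nontrivial element of \(M\) commutes with \(T\).
	Being abelian and transitive, \(T\) is its own centralizer in \(\Sym(K^2)\), so that \(M\cap T\neq 1\).
	As \(\SL_2(K)\) permutes the nontrivial translations transitively, we get \(T\subseteq M\), and hence \(T=M\) is normal.

	Now suppose that \(M\) is nonabelian simple.
	By (c), it remains to exclude the case where \(M\cong \PSL_e(r)\) and \(n=(r^e-1)/(r-1)\).
	Write \(r=\ell^f\) with \(\ell\) prime.
	If \(ef=2\) then \(n=\ell+1\), and if \((\ell,ef)=(2,6)\) then \(n\in\{9,21,63\}\); neither is possible.
	So by (d), there is a prime modulo which \(\ell\) has order \(ef\).
	It divides \(r^e-1\) but not \(r-1\), so it divides \(n\) and equals \(p\).
	In particular \(p>ef\), and \(p\nmid r^i-1\) for \(0<i<e\).

	Since \(|\Out(M)|\) divides \(2f(r-1)\), it is prime to \(p\), and we get \(T\subseteq M\).
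	On the other hand, the cyclic subgroup \(\IF_{r^e}^\times\subseteq \mathrm{GL}_e(r)\) has index prime to \(p\), so the Sylow \(p\)-subgroups of \(M\) are cyclic.
	This is a contradiction, as \(T\) is not cyclic.
\end{proof}

\subsection{The group generated by the family}

For \(c\in K\), we define a permutation of \(K^2\) by
\[\gamma_c(x,y)=(x,y+c^3x^2+c).\]
Then \(\gamma_0\) is the identity, and \(\gamma_1\) is the map \(\gamma\) from Theorem \ref{intro-plane}.
For \(c\neq 0\), we have
\begin{equation}\label{eq:conjugates}
	\gamma_c=\Delta_c^{-1}\gamma\Delta_c,\qquad \text{where } \Delta_c=\operatorname{diag}(c,c^{-1})\in \SL_2(K).
\end{equation}

\begin{lem}\label{SL2 and gamma}
	The group generated by \(\SL_2(K)\) and \(\gamma\) is \(\Alt(K^2)\).
\end{lem}
\begin{proof}
	This group is generated by elements of odd order \(p\), so it consists of even permutations.
	By \eqref{eq:conjugates} it contains \(\gamma_2\gamma^{-8}\), which is the translation by \((0,-6)\neq 0\).
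	Conjugating by \(\SL_2(K)\), it contains all of \(T\).
	Finally, \(\gamma\) does not normalize \(T\): it conjugates the translation by \((1,0)\) to the map \((x,y)\mapsto (x+1,y+2x+1)\).
	We conclude by Lemma \ref{overgroups}.
\end{proof}

\begin{prop}\label{generation}
	In the situation of Theorem \ref{intro-main}, the permutations \(g_t\) with \(t\in \IF_q\) generate \(\Alt(K^2)\).
\end{prop}
\begin{proof}
	Let \(G\) be the group they generate.
	The permutations \(U_t\) and \(V_t\) have order dividing \(p\), so \(G\subseteq \Alt(K^2)\).
	Since \(P_t(x)-P_{-t}(x)=2\theta tx\), the element \(N_t:=g_{-t}^{-1}g_t=U_tV_{-t}^{-1}V_tU_t\) of \(G\) is linear:
	\[N_t=\begin{pmatrix}1&t\\0&1\end{pmatrix}\begin{pmatrix}1&0\\2\theta t&1\end{pmatrix}\begin{pmatrix}1&t\\0&1\end{pmatrix}=\begin{pmatrix}1+2\theta t^2&2t(1+\theta t^2)\\2\theta t&1+2\theta t^2\end{pmatrix}.\]
	We claim that the group \(L\) generated by the \(N_t\) is \(\SL_2(K)\).
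	To see this, we use that
	\[\tr N_t=2+4\theta t^2\qquad \text{and}\qquad N_sN_t-N_tN_s=4\theta^2st(s^2-t^2)\begin{pmatrix}1&0\\0&-1\end{pmatrix}.\]

	Suppose \(L\) preserves a line or a pair of lines over \(\overline{\IF}_p\).
	A matrix exchanging two lines has trace zero, so in both cases the elements of \(L\) with nonzero trace have a common eigenvector.
	The trace of \(N_t\) vanishes for at most two values of \(t\).
	We can thus choose \(s,t\in \IF_q^\times\) with \(s\neq \pm t\), such that \(N_s\) and \(N_t\) have nonzero trace.
	But then \(N_sN_t-N_tN_s\) is invertible, which is a contradiction.

	If a matrix in \(\SL_2\) has order at most \(5\) in \(\PGL_2\), then the square of its trace is \(0\), \(1\), \(2\), \(4\), or a root of \(X^2-3X+1\).
	This allows at most \(11\) traces, whereas \(\tr N_t\) takes \((q+1)/2\geq 21\) values.
	So the image of \(L\) in \(\PGL_2\) is not isomorphic to \(\Alt(4)\), \(\Sym(4)\) or \(\Alt(5)\).

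	By (a), this image is conjugate to \(\PSL_2(K_0)\) or \(\PGL_2(K_0)\) for some finite field \(K_0\).
	The function \(\tr^2/\det\) is well defined on \(\PGL_2\) and invariant under conjugation, so \((\tr N_t)^2\in K_0\) for all \(t\in\IF_q\).
	Taking \(t=1\) and \(t=2\), we find that \(K_0\) contains \(\theta+\theta^2\) and \(4\theta+16\theta^2\), and hence \(12\theta\).
	Thus \(K\subseteq K_0\), and \(|L|\geq |\PSL_2(K)|\).
	As \(\SL_2(K)\) is perfect, it has no subgroup of index two, and the claim follows.

	Finally, \(g_1\) is the product of \(\gamma\) with an element of \(\SL_2(K)\).
	So \(\gamma\in G\), and we conclude by Lemma \ref{SL2 and gamma}.
\end{proof}

\section{Spectral gaps for alternating groups}\label{Sec:Gaps}

We can now combine the previous sections.
Assume \(p\geq 5\) and \(q\geq 41\).
By Lemma \ref{width computation} and Remark \ref{permanence} (2), the permutations \eqref{eq:generators} come from a family over \(\IF_q\) of width at most \((4,4)\).
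Propositions \ref{spectral estimate} and \ref{generation} then give
\begin{equation}\label{eq:main bound}
	\Big\|\sum_{t\in \IF_q}\rho(g_t)\Big\|\leq 4\sqrt{q}
\end{equation}
for every representation \(\rho\) of \(\Alt(K^2)\) without nonzero invariant vectors.

\subsection{Cayley graphs of fixed degree}

\begin{proof}[Proof of Theorem \ref{intro-main}]
	The first coordinate of \(g_t(0,1)\) is \(t\), so the \(g_t\) are pairwise distinct.
	The first coordinate of \(g_s(0,0)\) is \(0\), while that of \(g_t^{-1}(0,0)\) is \(t^3\).
	Hence \(g_s\neq g_t^{-1}\) for \(t\neq 0\), and \(\Sigma\) consists of \(2q-2\) nontrivial elements.
	It generates \(\Alt(K^2)\) by Proposition \ref{generation}.

	Let \(A\) be the operator \(\sum_{t\in \IF_q}g_t\) on the functions on \(\Alt(K^2)\) with sum zero.
	Since \(g_0\) is the identity, the adjacency operator on this space is \(A+A^*-2\).
	By \eqref{eq:main bound}, its norm is at most \(8\sqrt{q}+2\).
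	Finally, the function \(6\sqrt{2q-3}-8\sqrt{q}-2\) is increasing in \(q\), and it is positive at \(q=41\).
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro-all degrees}]
	For \(i\geq 3\), put \(d_i=2(5^i-1)\), so that \(d_3=248\) and \(5d_i\leq d_{i+1}\leq 6d_i\).
	Let \(j\) be maximal with \(d_j\leq d\).
	By repeated division with remainder, we can write
	\[d=r+\sum_{i=3}^jc_id_i,\qquad \text{with } 0\leq c_i\leq 5,\quad c_j\geq 1,\quad 0\leq r<248.\]
	Let \(K\) be a finite field containing \(\IF_{5^i}\) for all \(3\leq i\leq j\), and let \(\Sigma_i\subseteq \Alt(K^2)\) be the generating set of Theorem \ref{intro-main} for \(q=5^i\).

	We take for \(\Sigma\) the union of \(r\) distinct involutions and, for each \(i\), of \(c_i\) conjugates of \(\Sigma_i\).
	If \(K\) is large enough, this union can be made disjoint by choosing the conjugates at random.
	Indeed, the smallest nontrivial conjugacy class of \(\Alt(n)\) grows with \(n\), while \(d\) is fixed.
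	The triangle inequality now gives
	\[\lambda(\Alt(K^2),\Sigma)\leq 248+30\sum_{i=3}^j\sqrt{d_i}\leq \Big(\sqrt{248}+\frac{30}{1-5^{-1/2}}\Big)\sqrt{d}\leq 71\sqrt{d}.\qedhere\]
\end{proof}

\begin{cor}\label{mixing}
	In the situation of Theorem \ref{intro-main}, let \(1\leq j\leq |K|^2-2\), and let \(\Omega\) be the set of \(j\)-tuples of distinct points in \(K^2\).
	Let \(t_1,\ldots,t_r\in \IF_q\) be independent and uniformly distributed.
	Then for every \(\omega\in \Omega\), the total variation distance between the law of \(g_{t_r}\cdots g_{t_1}\omega\) and the uniform law on \(\Omega\) is at most \(\frac{1}{2}\sqrt{|\Omega|(16/q)^r}\).
\end{cor}
\begin{proof}
	The group \(\Alt(K^2)\) is transitive on \(\Omega\).
	By \eqref{eq:main bound}, the difference of the two laws therefore has \(\ell^2\)-norm at most \((4/\sqrt{q})^r\).
	The corollary follows from the Cauchy--Schwarz inequality.
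\end{proof}

After \(r\) steps the walk is supported on at most \(q^r\) tuples, so it cannot be close to uniform much before time \(\log|\Omega|/\log q\).
The corollary shows that it is close to uniform shortly after time \(\log|\Omega|/\log(q/16)\), uniformly in \(K\) and \(j\).

\subsection{A Selberg theorem for the plane}

We will use Selberg's theorem \cite{Selberg} in the following form, cf.~\cite[\S 4.4]{Lubotzky}.
There is a constant \(\kappa>0\) such that for every prime \(p\), and every vector \(\xi\) in a representation of \(\SL_2(\IF_p)\) without nonzero invariant vectors, we have
\[\max\left(\|\alpha\xi-\xi\|,\|\beta\xi-\xi\|\right)\geq \kappa\|\xi\|.\]

\begin{proof}[Proof of Theorem \ref{intro-plane}]
	As \(\alpha\) and \(\beta\) generate \(\SL_2(\IF_p)\), the first assertion is Lemma \ref{SL2 and gamma}.
	For the second, we may discard finitely many primes and assume \(p\geq 41\).
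	Let \(\xi\) be a unit vector in a representation of \(\Alt(\IF_p^2)\) without nonzero invariant vectors, and suppose that each of \(\alpha,\beta,\gamma\) moves \(\xi\) by at most \(\varepsilon\).
	We have to bound \(\varepsilon\) from below, independently of \(p\).

	By Selberg's theorem, \(\xi\) lies within distance \(\varepsilon/\kappa\) of a vector fixed by \(\SL_2(\IF_p)\).
	So every element of \(\SL_2(\IF_p)\) moves \(\xi\) by at most \(2\varepsilon/\kappa\).
	By \eqref{eq:conjugates}, every \(\gamma_c\) then moves \(\xi\) by at most \((1+4/\kappa)\varepsilon\).
	For \(c\in \IF_p\), put \(u=(c-c^3)/6\).
	Since \((u+1)^3+(u-1)^3-2u^3=6u\), we have
	\[\gamma^c=\gamma_c\,\gamma_{u+1}\,\gamma_{u-1}\,\gamma_{-u}^2.\]

	Now consider \eqref{eq:generators} with \(q=p\), \(K=\IF_p\) and \(\theta=1\).
	Then \(g_t=\gamma^{t^2}\beta^t\alpha^t\), so each \(g_t\) moves \(\xi\) by at most \((5+22/\kappa)\varepsilon\).
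	Averaging over \(t\) and applying \eqref{eq:main bound}, we get
	\[\Big(5+\frac{22}{\kappa}\Big)\varepsilon\geq \Big\|\xi-\frac{1}{p}\sum_{t\in \IF_p}g_t\xi\Big\|\geq 1-\frac{4}{\sqrt{p}}>\frac{1}{3}.\qedhere\]
\end{proof}

\end{document}
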